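\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,{\rm d}}

\begin{document}

\title[Maximal operators on Carnot groups]{On the endpoint regularity of the centered maximal operator on Carnot groups of step two}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\G$ be a Heisenberg group or, more generally, a Carnot group of step two, and let
$$Mf(x)=\sup_{r>0}\frac{1}{|B(x,r)|}\int_{B(x,r)}|f(y)|\dd y$$
be the centered maximal operator over Carnot--Carath\'eodory balls. We show that $\|\nabla Mf\|_{L^1(\G)}\le C\|\nabla f\|_{L^1(\G)}$ for every $f\in W^{1,1}(\G)$, where $\nabla$ is the horizontal gradient. The corresponding inequality holds for functions of bounded variation. This answers the endpoint question of Haj\l asz and Onninen for the centered operator on these groups.
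\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Kinnunen \cite{Ki} proved that the centered Hardy--Littlewood maximal operator $M$ is bounded on $W^{1,p}(\R^d)$ when $p>1$. Although $M$ is unbounded on $L^1$, Haj\l asz and Onninen \cite[Question 1]{HO} asked whether the estimate for the gradient survives at the endpoint:
\begin{equation}\label{HO}
\|\nabla Mf\|_{L^1}\le C\,\|\nabla f\|_{L^1}.
\end{equation}
On the line this was proved by Tanaka \cite{Ta} and by Aldaz and P\'erez L\'azaro \cite{AP} for the non-centered operator, and by Kurka \cite{Ku} for the centered one. In higher dimensions Luiro \cite{Lu} treated the non-centered operator on radial functions, and Weigt \cite{We} the non-centered operator over cubes. On $\Z^d$, Carneiro and Hughes \cite{CH}, continuing \cite{BCHP}, obtained $\|\nabla Mf\|_{l^1}\le C\|f\|_{l^1}$. The centered inequality \eqref{HO} in higher dimensions dates from 2026. It is due to OpenAI \cite{OA} for $d=2$ and to Long \cite{Lo} for all $d$, the latter also for convex bodies with $C^{1,\theta}$ boundary.

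\smallskip

These last proofs work with the identity $\nabla A_rf=A_r\nabla f$, where $A_r$ is the average over balls of radius $r$. Much less is known in geometries where this identity is missing. Buckley \cite{Bu} studied $M$ on Lipschitz and H\"older functions in metric spaces. Kinnunen and Tuominen \cite{KT} bounded a discretized maximal operator on the Haj\l asz space $M^{1,1}$, which in $\R^d$ is smaller than $W^{1,1}$. Carneiro and Gonz\'alez-Riquelme \cite{CGR} proved \eqref{HO} for the non-centered operator on the sphere, for polar functions. To our knowledge, \eqref{HO} has remained open for the centered operator on every non-commutative Carnot group, and so has its $BV$ version for characteristic functions.

\subsection{The sub-Riemannian analogue}
Let $m\ge2$ and $n\ge0$, and let $[\cdot,\cdot]:\R^m\times\R^m\to\R^n$ be a skew-symmetric bilinear map whose values span $\R^n$. The group $\G$ is $\R^m\times\R^n$, with points $x=(x',x'')$, product
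$$x\cdot y=\big(x'+y',\,x''+y''+\tfrac12[x',y']\big)$$
and dilations $\delta_rx=(rx',r^2x'')$. Every Carnot group of step two has this form. The Heisenberg groups are the case of a symplectic form, with $n=1$. Lebesgue measure $|\cdot|$ is the Haar measure, and $Q=m+2n$ is the homogeneous dimension.

\smallskip

We identify $e\in\R^m$ with $(e,0)$. For $|e|=1$, a \emph{line in direction $e$} is a curve $t\mapsto x\cdot te$, and $X_e$ denotes differentiation along these lines. The horizontal gradient is defined by $X_ef=e\cdot\nabla f$. Let $d$ be the associated Carnot--Carath\'eodory distance, with open balls $B(x,r)$, and put
$$A_rf(x)=\frac1{|B(x,r)|}\int_{B(x,r)}f(y)\dd y,\qquad Mf(x)=\sup_{r>0}A_r|f|(x).$$
Since $\G$ is not commutative, $X_e$ and $A_r$ do not commute. A function $f\in L^1(\G)$ belongs to $BV(\G)$ if its distributional horizontal gradient is a finite measure $Df$, and to $W^{1,1}(\G)$ if this measure has a density $\nabla f$. The perimeter of a set is the measure $P(E,\cdot)=|D\one_E|$, and $P(E)=P(E,\G)$.

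\begin{theorem}[Endpoint regularity in step two]\label{thm1}
There is a constant $C=C(\G)$ with the following properties.
\begin{enumerate}
\item[(i)] (Boundedness) If $f\in BV(\G)$, then $Mf\in L^{Q/(Q-1)}(\G)$ and
$$|DMf|(\G)\le C\,|Df|(\G).$$
\item[(ii)] (Sobolev regularity) If $f\in W^{1,1}(\G)$, then $Mf$ has a weak horizontal gradient in $L^1(\G)$ and \eqref{HO} holds.
\end{enumerate}
\end{theorem}

Our starting point is the argument of \cite{CH}. It looks at $Mf$ one line at a time, moves the radius of an extremal ball together with its center, and counts how much each point mass of $f$ can contribute. The count does not depend on where the extrema and the extremal radii lie, and it makes no use of commutativity. After rescaling, it suggests that a function of mass $\mu$ should cost only $\mu/r$ at radii near $r$. For $f$ itself the sum of these costs over all scales diverges. We charge instead the difference between $f$ and a regularization of $f$, for which the sum telescopes. This difference changes sign, so the radius must move at a speed adapted to the masses near the sphere (Lemmas \ref{conc} and \ref{radius}). The regularized level sets are close to half-spaces at most places and scales, and there their averages are monotone along suitable lines (Lemmas \ref{flat} and \ref{summability}).

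\smallskip

Several other ideas are borrowed. Concentration of directions in thin shells, and mixtures of radii with vanishing radial derivative, appear in the Euclidean argument of \cite{Lo}, which builds on \cite{OA}. We obtain concentration in a different way, from the semiconcavity of a variant of the distance to a measure of \cite{CCM}. The regularization is the one studied in \cite{CE}. Lemma \ref{summability} is a quantitative differentiation argument in the spirit of \cite{CKN}, and part (ii) follows the approach of \cite{La,LW}.

\medskip

\noindent{\it Remark 1:} The proof allows $n=0$, where it recovers the theorems of \cite{OA,Lo} for Euclidean balls without using them. The new cases are those with $n\ge1$.

\medskip

\noindent{\it Remark 2:} We use in an essential way that $d$ is geodesic and that the step is two. The proof does not cover Kor\'anyi balls or groups of higher step. It also gives no explicit value of $C$, and we do not address the continuity of $f\mapsto\nabla Mf$.

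\section{Proof of Theorem \ref{thm1} - Boundedness}

Constants $C$ depend only on $\G$ and may change from line to line. We write $B_r=B(0,r)$ and $a_\pm=\max\{\pm a,0\}$.

\subsection{Balls and spheres}
We rely on the following known facts.
\begin{itemize}
\item[(a)] The distance $d$ is geodesic, left invariant and homogeneous, and $|\nabla d(x,\cdot)|=1$ almost everywhere \cite{MS}. Also $|x'|\le d(0,x)$, with equality if $x''=0$.
\item[(b)] On a ball $B$ of radius $r$ one has the Poincar\'e and relative isoperimetric inequalities
\begin{gather*}
\int_B|F-F_B|\le Cr\,|DF|(B),\\
\min\{|B\cap A|,|B\setminus A|\}^{1-1/Q}\le C\,P(A,B),
\end{gather*}
where $F_B$ is the average of $F$ over $B$. The coarea formula, the Sobolev inequality, smooth approximation and local compactness hold for $BV$ functions as in $\R^d$; see \cite{GN}.
\item[(c)] (Dragoni, Liu and Zhang \cite{DLZ}) There is $C_0$ such that the function $t\mapsto d(x\cdot te,y)^2-C_0t^2$ is concave for all $x,y\in\G$ and all unit vectors $e$.
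\end{itemize}

Fix a unit vector $e$. For $y\ne0$ let $-\theta(y)$ be the right derivative of $t\mapsto d(te,y)$ at $t=0$. It is a two-sided derivative for almost every $y$. We have $|\theta|\le1$ and $\theta(\delta_ry)=\theta(y)$, and (c) gives
\begin{equation}\label{super}
d(x\cdot te,y)^2\le d(x,y)^2-2t\,d(x,y)\,\theta(x^{-1}y)+C_0t^2\qquad(t\in\R).
\end{equation}
Let $\sigma$ be the probability measure on the unit sphere for which
$$\int_\G F=Q|B_1|\int_0^\infty\!\int F(x\delta_r\omega)\dd\sigma(\omega)\,r^{Q-1}\dd r.$$
For $F\in L^1_{loc}(\G)$, each $x$ and almost every $r$, define
\begin{align*}
v_F(x,r)&=\frac Qr\int F(x\delta_r\omega)\,\theta(\omega)\dd\sigma(\omega),\\
\alpha_F(x,r)&=\frac Qr\Big(\int F(x\delta_r\omega)\dd\sigma(\omega)-A_rF(x)\Big).
\end{align*}
Then $\alpha_F=\partial_rA_rF$. Differentiating $\int F(y)\Phi(d(x,y))\dd y$ for smooth $\Phi$ shows that $v_F=X_eA_rF$ in the sense of distributions, and pointwise if $v_F$ is continuous. The case $F=1$ gives $\int\theta\dd\sigma=0$. Hence, for any $c\in\R$,
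\begin{equation}\label{speed}
v_F(x,r)-c\,\alpha_F(x,r)=\frac Qr\int\big(F(x\delta_r\omega)-A_rF(x)\big)\big(\theta(\omega)-c\big)\dd\sigma(\omega).
\end{equation}
This is the derivative of the average when the center moves with speed $1$ and the radius with speed $-c$. The nested balls of \cite{CH} correspond to $c=-1$.

\smallskip

By (c), the sub-Laplacian of $d(x,\cdot)^2$ is at most $2mC_0$ in the sense of distributions. Test this against $\psi\min\{1,(r-d(x,\cdot))_+/h\}$ with $\psi\ge0$, use (a), and let $h\to0$. For $r\in[\frac12,3]$ we obtain the trace inequality
\begin{equation}\label{trace}
\int\psi(x\delta_r\omega)\dd\sigma(\omega)\le C\Big(|D\psi|(B(x,r))+\int_{B(x,r)}\psi\Big).
\end{equation}
It holds for every such $r$ if $\psi$ is Lipschitz, and by approximation for almost every such $r$ if $\psi\in BV_{loc}$. Applying it to a bump function, and to $|F-A_rF(x)|$ together with (b), we get
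\begin{equation}\label{upper}
\sigma(B(y,s))\le Cs^{Q-1},\qquad |v_F(x,r)|+|\alpha_F(x,r)|\le C\,|DF|(B(x,r)).
\end{equation}

\subsection{The double counting argument}
Throughout this subsection $I\subset B_{25}$ is a segment of a line in direction $e$, and $\kappa>0$ is the constant that will be fixed in Lemma \ref{flat}. We call $F\in BV_{loc}(\G)$ \emph{$T$-monotone along $I$} if
\begin{equation}\label{mono}
v_F(x,r)\ge\kappa\,|DF|(B(x,r))-T\quad\text{for all }x\in I\text{ and a.e. }r\in[\tfrac12,3].
\end{equation}
If $\pi$ is an absolutely continuous probability measure on the radii, we write $v_F(\pi)=\int v_F(x,r)\dd\pi(r)$, and similarly for other functions of $r$.

\subsubsection{Choice of the speed}
The first lemma says that, for most centers, one value of $c$ suits almost all the mass in a thin shell. No bound on the mass of the shell is assumed.

\begin{lemma}[Concentration lemma]\label{conc}
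Let $S$ be a finite measure on $B_{30}$, let $T>0$ and $0<\eta\le\frac12$, and put $\rho=\eta^8$. There is a set $Z\subset I$ of length at most $C\eta$ with the following property. If $x\in I\setminus Z$, $s\in[\frac12,3]$ and $S(B(x,s))\le T$, then for some $c\in[-1,1]$
$$S\big(\{y\in\Sigma:\ w_c(y)>C\eta\}\big)\le4\eta T,$$
where
$$\Sigma=\{y:|d(x,y)-s|\le5\rho\},\qquad w_c(y)=\sup_{z\in B(y,5\rho)}|\theta(x^{-1}z)-c|.$$
\end{lemma}

\begin{proof}
Parametrize the line as $x_t=x_0\cdot te$. For each integer $1\le i\le\eta^{-1}+2$ with $i\eta T\le S(\G)$, put
$$\Phi_i(t)=\inf_{(\mu,z)}\int d(x_t,z(y))^2\dd\mu(y).$$
The infimum is over measures $0\le\mu\le S$ of mass $i\eta T$ and Borel maps $z$ with $d(z(y),y)<5\rho$. These masses are at most $2T$. Hence $\Phi_i(t)-2C_0Tt^2$ is concave, and $\Phi_i$ is $CT$-Lipschitz near $I$. With $h=\eta^4$, the function
$$\Delta_i(t)=h^{-1}\big(2\Phi_i(t)-\Phi_i(t+h)-\Phi_i(t-h)\big)+4C_0Th$$
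is therefore nonnegative, and its integral over $I$ is at most $CTh$. Let $Z$ be the set where $\Delta_i>\eta^2T$ for some $i$. Its length is at most $C\eta^{-1}h\eta^{-2}=C\eta$.

\smallskip

Let $x=x_t\notin Z$. Suppose that a pair $(\mu,z)$ comes within $C\rho T$ of the infimum at $t$, and define its slope by
$$-2\int d(x,z(y))\,\theta(x^{-1}z(y))\dd\mu(y).$$
Use this pair as a competitor at $t\pm h$ and apply \eqref{super}. Up to an error $CT(\rho/h+h)=C\eta^4T$, the slope is at least $(\Phi_i(t+h)-\Phi_i(t))/h$ and at most $(\Phi_i(t)-\Phi_i(t-h))/h$. Thus
\begin{equation}\label{slopes}
\text{the slopes of two such pairs differ by at most }C\eta^2T.
\end{equation}

We may assume that $S(\Sigma)>4\eta T$. Let $\mu_0$ be the restriction of $S$ to $B(x,s-5\rho)$, and choose $i$ so that $U=i\eta T-\mu_0(\G)$ lies in $[\eta T,2\eta T)$. Every $\mu\le S$ of mass $i\eta T$ satisfies
$$\int d(x,y)^2\dd\mu\ge\int d(x,y)^2\dd\mu_0+U(s-5\rho)^2.$$
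So if $\mu_1\le S$ has mass $U$ and is carried by $\Sigma$, then $(\mu_0+\mu_1,z)$ comes within $C\rho T$ of the infimum for every admissible $z$. We take $z$ to be the identity off $\Sigma$, and note that $|d(x,z(y))-s|\le10\rho$ on $\Sigma$. By \eqref{slopes}, the average of $\theta(x^{-1}z(y))$ with respect to $\mu_1$ varies by at most $C_1\eta$ over all choices of $\mu_1$ and $z$.

\smallskip

Let $\theta^+(y)$ and $\theta^-(y)$ be the supremum and the infimum of $\theta(x^{-1}\cdot)$ on $B(y,5\rho)$. A set $\{\theta^+>a\}$ is a countable union of balls $B(z,5\rho)$ with $\theta(x^{-1}z)>a$, so on it we can select such a $z=z(y)$ in a Borel way. The same holds for $\{\theta^-<a\}$. Let $c$ be the least number in $[-1,1]$ with $S(\Sigma\cap\{\theta^+>c\})\le U$. Then $S(\Sigma\cap\{\theta^+\ge c\})\ge U$, so one of the averages above exceeds $c-\eta$. It follows that
$$S\big(\Sigma\cap\{\theta^-<c-(C_1+1)\eta\}\big)<U.$$
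Outside a subset of $\Sigma$ of measure $2U\le4\eta T$ we thus have $w_c\le(C_1+1)\eta$.
\end{proof}

\subsubsection{The contribution of each point}
From now on $\gamma=1/24$.

\begin{lemma}\label{radius}
Let $F$ be $T$-monotone along $I$ and let $0<\ell\le1$. There is a set $Z\subset I$ of length at most $C\ell^\gamma$ such that, at every $x\in I\setminus Z$,
$$v_F(\pi)_-\le v_F(\pi')_-+|\alpha_F(\pi)-\alpha_F(\pi')|+C\ell^\gamma T$$
whenever $\pi$ and $\pi'$ are absolutely continuous probability measures on a common interval $J\subset[\frac12,3]$ of length at most $2\ell$.
\end{lemma}

\begin{proof}
The left-hand side is at most $T$, so we may assume that $T>0$, that $\ell$ is small and that $v_F(\pi)<0$. Let $S$ be the restriction of $|DF|$ to $B_{30}$, and write $S(r)=S(B(x,r))$. By \eqref{mono} we have $S(\pi)\le T/\kappa$, and hence $S(s)\le T/\kappa$ for $s=\inf J$. Apply Lemma \ref{conc} with $T/\kappa$ in place of $T$ and with $\eta=\ell^\gamma$, so that $\rho=\ell^{1/3}$. This gives $Z$, and for $x\notin Z$ a number $c$ with
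\begin{equation}\label{wc}
\int_{\Sigma\cap B(x,r)}w_c\dd S\le C\eta\,(S(r)+T)\qquad(r\in J).
\end{equation}

Translate so that $x=0$, and let $r'\le r$ lie in $J$. Given $\omega$ on the unit sphere, let $\xi$ be a unit speed geodesic from $\omega$ to $0$. Put $t_i=(3/4)^i\rho$ and
$$V_i(r)=B\big(\delta_r\xi(t_i),\,rt_i/2\big),\qquad i\ge0.$$
These balls shrink to $\delta_r\omega$, and consecutive ones share a fixed proportion of their volume. The same is true of the pair $V_0(r)$, $V_0(r')$, because the group law gives $d(\delta_rz,\delta_{r'}z)\le C\ell^{1/2}$ for $z\in B_1$. Moreover $V_i(r)$ is contained in
$$G_i(\omega,r)=\big\{y\in B(\delta_r\omega,\tfrac32rt_i):\ \tfrac12rt_i<r-d(0,y)<\tfrac32rt_i\big\}.$$
If $\delta_r\omega$ and $\delta_{r'}\omega$ are Lebesgue points of $F$, the Poincar\'e inequality along the two chains yields
$$|F(\delta_r\omega)-F(\delta_{r'}\omega)|\le C\sum_{i\ge0}t_i^{1-Q}\big\{S(G_i(\omega,r))+S(G_i(\omega,r'))\big\}.$$

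Multiply by $|\theta(\omega)-c|$, integrate in $\omega$, and count the contribution of a fixed point $y$. Its distance from $0$ allows $y\in G_i(\omega,r)$ for only a bounded number of indices $i$. For each of them, \eqref{upper} confines $\omega$ to a set of measure $Ct_i^{Q-1}$. Whenever $y$ contributes, $y\in\Sigma\cap B_r$ and $|\theta(\omega)-c|\le w_c(y)$. The terms with $r'$ behave in the same way. Therefore, for almost all $r'\le r$,
$$\int|F(\delta_r\omega)-F(\delta_{r'}\omega)|\,|\theta(\omega)-c|\dd\sigma(\omega)\le C\int_{\Sigma\cap B_r}w_c\dd S.$$
By \eqref{upper}, replacing $r$ with $r'$ in the terms $A_rF$ and $Q/r$ of \eqref{speed} costs at most $C\ell S(r)$. With \eqref{wc} we conclude that, for almost all $r,r'\in J$,
$$\big|(v_F-c\alpha_F)(x,r)-(v_F-c\alpha_F)(x,r')\big|\le C\eta\,\big(S(r)+S(r')+T\big).$$
Integration against $\pi\otimes\pi'$ gives
$$-v_F(\pi)\le-v_F(\pi')+|\alpha_F(\pi)-\alpha_F(\pi')|+C\eta\,(S(\pi')+T).$$
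Finally, $\kappa S(\pi')\le v_F(\pi')_++T$ by \eqref{mono}, and $C\eta\le\kappa$ for small $\ell$. Since $-a+a_+=a_-$, the lemma follows.
\end{proof}

\subsubsection{The estimate on a line}
Fix a $C^2$ function $W\ge0$ on $(\frac12,3)$ that vanishes on $[1,2]$ and, near each endpoint, equals minus the logarithm of the distance to that endpoint. It will keep the maximizing radius in the interior.

\begin{lemma}\label{line}
Let $f$ be Lipschitz. Suppose that $F_j$ is $T_j$-monotone along $I$ for each $j\ge0$, and that $\E>0$ satisfies
\begin{equation}\label{defE}
\sum_{j\ge0}\Big(2^{-\gamma j}T_j+2^j\|f-F_j\|_{L^1(B_{30})}\Big)\le\E.
\end{equation}
Then the function
$$\M f(x)=\max_{1/2<r<3}\big\{A_rf(x)-\E\,W(r)\big\}$$
is Lipschitz on $I$, and $\int_I(X_e\M f)_-\le C\E$.
\end{lemma}

\begin{proof}
The averages $A_rf$ are uniformly Lipschitz along $I$ by \eqref{upper}, so $\M f$ is Lipschitz. Let $x$ be a point of differentiability, and let $r_0$ maximize $g(r)=A_rf(x)-\E W(r)$. Then $X_e\M f(x)=v_f(x,r_0)$.

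\smallskip

The function $g$ tends to $-\infty$ at both endpoints. By the intermediate value theorem, for each $j\ge2$ there is an interval of length $2^{-j}$ in $(\frac12,3)$ that contains $r_0$ and at whose ends $g$ takes equal values. Let $\pi_j$ be the uniform measure on it. Then
$$\alpha_f(\pi_j)=\E\,W'(\pi_j),\qquad N_j:=v_f(\pi_j)_-\longrightarrow(X_e\M f(x))_-.$$
Put $\tau_j=2^j\|f-F_j\|_{L^1(B_{30})}$. In polar coordinates, a unit point mass contributes at most $C2^j$ to $v(\pi_j)$ and to $\alpha(\pi_j)$, wherever it lies. Hence
\begin{equation}\label{mass}
|v_f(\pi)-v_{F_j}(\pi)|+|\alpha_f(\pi)-\alpha_{F_j}(\pi)|\le C\tau_j\qquad\text{for }\pi=\pi_j,\,\pi_{j+1}.
\end{equation}
Let $Z_j$ be the set given by Lemma \ref{radius} for $F_j$ and $\ell=2^{-j}$. We claim that, for $j\ge j_0=j_0(\G)$,
\begin{equation}\label{step}
N_{j+1}\le N_j+C\big(\tau_j+2^{-\gamma j}T_j+2^{-j/2}\E\big)+T_j\one_{Z_j}(x).
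\end{equation}

If $v_{F_j}(\pi_{j+1})\ge0$ or $x\in Z_j$, this follows from \eqref{mass} and \eqref{mono}. Otherwise \eqref{mono} and \eqref{upper} give $|\alpha_{F_j}(\pi_{j+1})|\le CT_j$, and so
$$\E\,|W'(\pi_{j+1})|\le C(T_j+\tau_j)\le C2^{\gamma j}\E.$$
Some point in the support of $\pi_{j+1}$ is then at distance at least $2^{-\gamma j}/C$ from $\{\frac12,3\}$. For $j\ge j_0$ it follows that $|W''|\le C2^{2\gamma j}$ on the supports of both $\pi_j$ and $\pi_{j+1}$. Thus
$$|\alpha_f(\pi_j)-\alpha_f(\pi_{j+1})|\le C2^{-(1-2\gamma)j}\E,$$
and \eqref{step} follows from Lemma \ref{radius} and \eqref{mass}.

\smallskip

Since $N_{j_0}\le T_{j_0}+C\tau_{j_0}\le C\E$, summing \eqref{step} gives
$$(X_e\M f)_-\le C\E+\sum_{j\ge j_0}T_j\one_{Z_j}.$$
The length of $Z_j$ is at most $C2^{-\gamma j}$, so integration over $I$ completes the proof.
\end{proof}

\subsection{Almost minimal sets}
We now construct the functions $F_j$, one level set at a time. Call a set $A$ of locally finite perimeter \emph{$\Psi$-minimal} if
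\begin{equation}\label{cacc}
\int\chi\dd P(A,\cdot)\le\int_{A'}\big(|\nabla\chi|+2\chi\big)+\Psi
\end{equation}
for both $A'=A$ and $A'=\G\setminus A$, and for all Lipschitz $0\le\chi\le1$ supported in $B_{30}$. A \emph{half-space with normal $\nu$} is a set $H=\{y:y'\cdot\nu>b\}$ with $|\nu|=1$ and $b\in[-\infty,\infty]$. We call $A$ \emph{$(\epsilon,\nu)$-flat} if $|(A\triangle H)\cap B_{30}|\le\epsilon$ for such an $H$.

\subsubsection{Regularization}
Let $E$ have finite measure and finite perimeter. For $i\in\Z$ let $E^i$ minimize
$$|E\triangle A|+2^iP(A)$$
among all sets $A$. Minimizers exist by compactness and lower semicontinuity.

\begin{lemma}\label{reg}
We have
\begin{equation}\label{telescope}
\sum_{i\in\Z}2^{-i}|E\triangle E^i|\le2P(E).
\end{equation}
The set $E^0$ is $0$-minimal. For $j\ge0$, the set $E^{-2j}$ is $\Psi_j(E)$-minimal, where
$$\Psi_j(E)=C_2\sum_{i=-2j}^02^{-i}|(E\triangle E^i)\cap B_{31}|$$
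and $C_2\ge1$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $K_i$ be the minimum value. Using $E$ and $E^i$ as competitors gives $K_i\le2^iP(E)$ and $K_{i+1}\le2K_i-|E\triangle E^i|$. Hence
$$2^{-i}|E\triangle E^i|\le2\big(2^{-i}K_i-2^{-i-1}K_{i+1}\big),$$
and \eqref{telescope} follows by telescoping.

\smallskip

By the coarea formula, $\one_{E^i}$ also minimizes $\|\one_E-g\|_{L^1}+2^i|Dg|(\G)$ among functions. Compare it with $\psi g+(1-\psi)\one_{E^i}$, where $g\in BV_{loc}$ and $0\le\psi\le1$ is Lipschitz with compact support. This gives
\begin{equation}\label{compare}
\int\psi\dd P(E^i,\cdot)\le\int\psi\dd|Dg|+\int\big(2^{-i}\psi+|\nabla\psi|\big)\,|g-\one_{E^i}|.
\end{equation}
The choices $i=0$, $\psi=\chi$ and $g=0$ or $g=1$ show that $E^0$ is $0$-minimal.

\smallskip

Now let $A=E^{-2j}$ and $\psi=\min\{1,(31-d(0,\cdot))_+\}$. Apply \eqref{compare} with $g=\one_{E^{i+1}}$ for $-2j\le i<0$, and with $g=(1-\chi)\one_A$ for $i=0$. Adding these inequalities, we find
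$$\int\psi\dd P(A,\cdot)\le\int\psi(1-\chi)\dd P(A,\cdot)+\int_A\big(|\nabla\chi|+2\chi\big)+\Psi_j(E).$$
This is \eqref{cacc} for $A'=A$. For the complement use $g=\one_A+\chi\one_{\G\setminus A}$.
\end{proof}

\subsubsection{Monotonicity of flat sets}
The next lemma replaces the identity $\nabla A_r=A_r\nabla$.

\begin{lemma}\label{flat}
There are $\epsilon,\kappa>0$, depending only on $\G$, with the following property. Let $A$ be $\Psi$-minimal and $(\epsilon,\nu)$-flat, with half-space $H=\{y'\cdot\nu>b\}$, and let $e\cdot\nu\ge\frac34$. Then
\begin{equation}\label{calib}
v_{\one_A}(x,r)\ge\kappa\,P(A,B(x,r))-C\Psi
\end{equation}
for all $x\in B_{25}$ and almost every $r\in[\frac12,3]$. If $\Psi=0$, then $A$ agrees with $H$ almost everywhere in $B_{25}\cap\{|y'\cdot\nu-b|>1\}$.
\end{lemma}

\begin{proof}
We shall choose small constants $a_1$, then $a\le a_1/4$, and then $\epsilon$.

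\smallskip

\noindent{\it Step 1: away from $\partial H$.} Let $y\in B_{29}$ satisfy $|y'\cdot\nu-b|\ge2a$. We claim that
\begin{equation}\label{clear}
|(A\triangle H)\cap B(y,a)|+P(A,B(y,a))\le C\Psi.
\end{equation}
Passing to complements if necessary, assume that $B(y,2a)$ misses $H$. Put $V(s)=|A\cap B(y,s)|$, so that $V(2a)\le\epsilon$. Radial cutoffs in \eqref{cacc} give $P(A,B(y,s))\le V'+2V+\Psi$ for almost every $s\in[a,2a]$. For small $\epsilon$ the isoperimetric inequality absorbs the term $2V$, and
$$V(s)^{1-1/Q}\le C\,P(A,B(y,s))\le C\big(V'(s)+\Psi\big).$$
If $V(a)=0$, then \eqref{clear} is trivial. If $V'<\Psi$ on a set of positive measure in $[a,2a]$, then \eqref{clear} follows from the last display. In the remaining case $(V^{1/Q})'\ge1/C$ on $[a,2a]$, which contradicts $V(2a)\le\epsilon$.

\smallskip

This proves \eqref{clear}, and with it the last assertion of the lemma. Put $\beta=(b-x'\cdot\nu)/r$. Covering by balls of radius $a/2$ and using \eqref{trace} with cutoffs, we also obtain
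\begin{equation}\label{offstrip}
\sigma\big(\{\omega:\ x\delta_r\omega\in A\triangle H,\ |\omega'\cdot\nu-\beta|\ge4a\}\big)\le C\Psi.
\end{equation}

\smallskip

\noindent{\it Step 2: the case $|\beta|\le1-a_1$.} If $|\beta|<1$, the set $\{\omega'\cdot\nu=\beta\}$ is $\sigma$-null. Otherwise $y'\cdot\nu=\beta\,d(0,y)$ on a set of positive measure, and comparing gradients there contradicts (a). By compactness, $\sigma(\{|\omega'\cdot\nu-\beta|<4a\})\to0$ as $a\to0$, uniformly in $\nu$ and in $|\beta|\le1-a_1$.

\smallskip

In particular $v_{\one_H}$ is continuous in this range and equals $X_eA_r\one_H$. Moving the center from $x$ to $x\cdot te$ has the same effect on $A_r\one_H$ as lowering $b$ by $t\,e\cdot\nu$. Also, $B(x,r)$ contains the ball of radius $a_1r$ centered at the point $x\cdot r\beta\nu\in\partial H$. Hence $v_{\one_H}(x,r)\ge c_1$ for some $c_1=c_1(a_1)>0$. For small $a$, \eqref{offstrip} now gives $v_{\one_A}\ge c_1/2-C\Psi$. Since $P(A,B(x,r))\le C+\Psi$ by \eqref{cacc}, we get \eqref{calib}.

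\smallskip

\noindent{\it Step 3: the case $|\beta|>1-a_1$.} Replacing $(A,\nu,e)$ with $(\G\setminus A,-\nu,-e)$ if necessary, assume $\beta>1-a_1$. Suppose $\omega'\cdot\nu\ge1-2a_1$. For $t>0$ we have $d(-te,\omega)\ge1-2a_1+\frac34t$, and \eqref{super} yields
$$\theta(\omega)\ge\tfrac34-2a_1/t-C_0t/2.$$
Taking $t=\sqrt{a_1}$ with $a_1$ small, we get $\theta(\omega)\ge\frac12$. Let $q=\sigma(\{\omega:x\delta_r\omega\in A\})$. By \eqref{offstrip}, $v_{\one_A}(x,r)\ge q/C-C\Psi$. On the other hand, radial cutoffs in \eqref{cacc} give
$$P(A,B(x,r))\le Cq+2|A\cap B(x,r)|+\Psi.$$
Here $|A\cap B(x,r)|\le\epsilon+Ca_1$, so the isoperimetric inequality absorbs the middle term. This proves \eqref{calib}.
\end{proof}

\subsection{The summability argument}
Fix $0\le f\in C_c^\infty(\G)$ and let $E_\lambda=\{f>\lambda\}$. We ignore the null set of levels $\lambda>0$ with $P(E_\lambda)=\infty$. The set of minimizers $E^i$ is compact in $L^1_{loc}$ and depends upper semicontinuously on $\one_E\in L^1$. By the measurable selection theorem we may thus choose $E^i_\lambda$ measurably in $\lambda$.

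\smallskip

For $k\in\Z$ let $\mathcal N_k$ be a maximal $2^k$-separated subset of $\G$. Given $y\in\mathcal N_k$, to \emph{rescale at $(k,y)$} means to use the coordinates $z\mapsto y\,\delta_{2^k}z$. In these coordinates $B(y,2^k)$ becomes $B_1$, and $E^{k+i}$ becomes the minimizer of index $i$. Let $\epsilon$ be as in Lemma \ref{flat}.

\begin{lemma}[Summability lemma]\label{summability}
There are unit vectors $\nu_{k,y}$ and measurable sets $\Lambda_{k,y}\subset(0,\infty)$ with
$$\sum_{k\in\Z}\sum_{y\in\mathcal N_k}2^{k(Q-1)}|\Lambda_{k,y}|\le C\,\|\nabla f\|_{L^1}$$
such that, after rescaling at $(k,y)$, the set $E_\lambda$ is $(\epsilon/2,\nu_{k,y})$-flat for every $\lambda\notin\Lambda_{k,y}$.
\end{lemma}

\begin{proof}
Let $e^{s\Delta}$ be the heat semigroup of the sub-Laplacian. It acts by convolution with a strictly positive, symmetric Schwartz kernel of integral one \cite{VSC}. Let $E$ have finite measure and perimeter. For an integer $N\ge1$ put
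$$w_k=e^{4^k\Delta}D\one_E,\qquad R_k=e^{(4^k-4^{k-N})\Delta}|w_{k-N}|-|w_k|\ \ge0.$$
Then $\int R_k=\|w_{k-N}\|_{L^1}-\|w_k\|_{L^1}$, and so $\sum_k\int R_k\le NP(E)$. Call $E$ \emph{$N$-regular at $(k,y)$} if
$$\int_{B(y,2^k)}R_k+2^{-k}\big|(E\triangle E^k)\cap B(y,N2^k)\big|\le\frac{2^{k(Q-1)}}N.$$
By \eqref{telescope} and bounded overlap, the sum of $2^{k(Q-1)}$ over the pairs at which $E$ is not $N$-regular is at most $C_NP(E)$. Let $\Lambda_{k,y}$ be the set of $\lambda$ for which $E_\lambda$ is not $N$-regular at $(k,y)$. The stated sum is then at most $C_N\|\nabla f\|_{L^1}$, by the coarea formula. It remains to choose $N=N(\G)$ and the vectors $\nu_{k,y}$.

\smallskip

\noindent{\it Claim: if $E_N$ is $N$-regular at $(0,0)$ and $N\to\infty$, then a subsequence converges in $L^1_{loc}$ to a half-space.}

\smallskip

By \eqref{compare} with $g=0$, the sets $E_N^0$ have locally bounded perimeters. So along a subsequence both $E_N^0$ and $E_N$ converge to a set $E$. Choose $x_N\in B_1$ with $R_0(x_N)\le C/N$, and a unit vector $\nu_N$ with $\nu_N\cdot w_0(x_N)=|w_0(x_N)|$. We may assume that $\nu_N\to\nu$. Write $W_N=e^{4^{-N}\Delta}D\one_{E_N}$. By the semigroup property,
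$$e^{(1-4^{-N})\Delta}\big(|W_N|-\nu_N\cdot W_N\big)(x_N)=R_0(x_N)\longrightarrow0.$$
Since the kernel is positive, $|W_N|-\nu_N\cdot W_N\to0$ in $L^1_{loc}$. Also $W_N\to D\one_E$ in the sense of distributions, because $\nabla e^{s\Delta}\phi\to\nabla\phi$ in $L^1$ as $s\to0$ for test functions $\phi$. Hence $(\nu-\xi)\cdot D\one_E\ge0$ for every unit vector $\xi$. Taking $\xi=-\nu$, and then letting $\xi\to\nu$, we find that $X_\nu\one_E\ge0$ and that $X_\zeta\one_E=0$ for $\zeta\perp\nu$.

\smallskip

In step two such a set is a half-space \cite{FSS}. Indeed, up to null sets, $E$ is mapped into itself by right multiplication by
$$t\zeta\cdot s\nu\cdot(-t\zeta)=\big(s\nu,\,st[\zeta,\nu]\big),\qquad s>0,\ t\in\R.$$
Letting $s\to0$ with $st$ fixed gives invariance under $(0,\R[\zeta,\nu])$. The brackets of vectors orthogonal to $\nu$ span the remaining directions of $\R^n$. So $\one_E$ is a nondecreasing function of $y'\cdot\nu$, and the claim follows.

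\smallskip

Call a set \emph{trivial} if it is within $\epsilon/2$ of $\emptyset$ or of $\G$ in $L^1(B_{30})$. Trivial sets are $(\epsilon/2,\nu)$-flat for every $\nu$. For large $N$, every nested family of sets that are $N$-regular at $(0,0)$ is $(\epsilon/2,\nu)$-flat with a common $\nu$. To see this, suppose that it fails for a sequence of families with $N\to\infty$. Each family contains a nontrivial set. By the claim, a subsequence of these sets converges to a half-space $H\ne\emptyset,\G$, with normal $\nu$ say. Each family also contains a set that is not $(\epsilon/2,\nu)$-flat, and a further subsequence of those converges to a half-space nested with $H$. That half-space has normal $\nu$, a contradiction. We fix such an $N$ and apply this, after rescaling, to the family $\{E_\lambda:\lambda\notin\Lambda_{k,y}\}$.
\end{proof}

\subsection{Conclusion}

\subsubsection{The error at one place and scale}
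Rescale at $(k,y)$, write $\nu=\nu_{k,y}$ and $\Lambda=\Lambda_{k,y}$, and define
$$F_j=\int_0^\infty\one_{E_\lambda^{-2j}}\dd\lambda,\qquad T_j=C_3\Big(|\Lambda|+\int_0^\infty\Psi_j(E_\lambda)\dd\lambda\Big).$$
If $C_3$ is large, $F_j$ is $T_j$-monotone along every segment in $B_{25}$ whose direction satisfies $e\cdot\nu\ge\frac34$. Indeed, let $A=E_\lambda^{-2j}$. If $\lambda\notin\Lambda$ and $\Psi_j(E_\lambda)\le\epsilon/2$, then $A$ is $(\epsilon,\nu)$-flat and \eqref{calib} applies with $\Psi=\Psi_j(E_\lambda)$. The other levels have measure at most $|\Lambda|+\frac2\epsilon\int\Psi_j(E_\lambda)\dd\lambda$. For them we use $|v_{\one_A}|\le C$ and $P(A,B(x,r))\le C+\Psi_j(E_\lambda)$. Integration in $\lambda$ gives \eqref{mono}.

\smallskip

Let $\E_{k,y}$ be the left-hand side of \eqref{defE} for these $F_j$ and $T_j$. We undo the rescaling and use bounded overlap, \eqref{telescope} and Lemma \ref{summability}. For each $j$,
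\begin{align*}
\sum_{k,y}2^{k(Q-1)}\,T_j&\le C(j+1)\,\|\nabla f\|_{L^1},\\
\sum_{k,y}2^{k(Q-1)}\,\|f-F_j\|_{L^1(B_{30})}&\le C4^{-j}\,\|\nabla f\|_{L^1},
\end{align*}
where each summand is computed in its own rescaled coordinates. Therefore
\begin{equation}\label{total}
\sum_{k,y}2^{k(Q-1)}\,\E_{k,y}\le C\,\|\nabla f\|_{L^1}.
\end{equation}
Enlarging the numbers $\E_{k,y}$ slightly, we may assume that they are positive.

\subsubsection{Counting crossings}
The function $Mf\ge f$ is Lipschitz by \eqref{upper}, and $\nabla Mf=\nabla f$ almost everywhere on $\{Mf=f\}$. On $\{Mf>f\}$ the supremum is attained at a positive radius. Split this set into disjoint measurable sets $\Omega_{k,y}\subset B(y,2^k)$ such that each point of $\Omega_{k,y}$ has an extremal radius in $[2^k,2^{k+1}]$.

\smallskip

Take a finite set of unit vectors so dense that, for every unit vector $\nu$, its members $e$ with $e\cdot\nu\ge\frac34$ span $\R^m$. In view of \eqref{total}, the inequality \eqref{HO} for $f$ will follow once we show, for each $e$ in this set, that
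\begin{equation}\label{goal}
\sum_{(k,y):\ e\cdot\nu_{k,y}\ge3/4}\ \int_{\Omega_{k,y}}|X_eMf|\le\tfrac12\|X_ef\|_{L^1}+C\sum_{k,y}2^{k(Q-1)}\E_{k,y}.
\end{equation}
Lebesgue measure decomposes as $\dd t\dd L$ over the lines $L$ in direction $e$. The lines meeting a ball of radius $2^k$ have measure $C2^{k(Q-1)}$ at most.

\smallskip

Fix a pair $(k,y)$ in the sum and rescale. For a line $L$ meeting $\Omega=\Omega_{k,y}\subset B_1$, put
$$I=\{x\in L:-1\le x'\cdot e\le20\},\qquad I^*=\{x\in L:19\le x'\cdot e\le20\}.$$
Then $\Omega\cap L\subset I\subset B_{25}$. Let $\M f$ be the function of Lemma \ref{line} with $\E=\E_{k,y}$. We have $\M f\le Mf$, with equality on $\Omega$. By the area formula,
$$\int_{\Omega\cap L}|X_eMf|=\int_0^\infty\#\{x\in\Omega\cap L:\ \M f(x)=\lambda\}\dd\lambda.$$
For almost every $\lambda$, the function $\M f$ crosses the level $\lambda$ on $I$ finitely many times, alternately upward and downward. The crossings counted here are of three kinds.

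\smallskip

(1) Crossings other than a final upward one. Their number is at most twice the number of downward crossings. Their integral in $\lambda$ is thus at most $2\int_I(X_e\M f)_-\le C\E_{k,y}$, by Lemma \ref{line}.

\smallskip

(2) A final upward crossing $x\in\Omega$ with $\lambda<\max_{I^*}f$. Here $Mf(x)=\lambda$, and $Mf>\lambda$ on the part of $I$ beyond $x$. So $x$ is the left endpoint of a component of $L\cap\{Mf>\lambda\}$ that contains a component of $L\cap\{f>\lambda\}$. The sets $\Omega_{k,y}$ are disjoint. Hence, over \emph{all} pairs $(k,y)$ together, there are no more such crossings than components of $L\cap\{f>\lambda\}$. Integration in $\lambda$ and $L$ gives $\frac12\|X_ef\|_{L^1}$.

\smallskip

(3) A final upward crossing $x\in\Omega$ with $\lambda\ge\max_{I^*}f$. These levels have measure at most $(\sup_\Omega Mf-\max_{I^*}f)_+$. To estimate this, note that $z'\cdot\nu\ge-1+18\cdot\frac34>12$ for $z\in I^*$, while the balls $B(x,r)$ with $x\in\Omega$ and $r\le2$ lie in $B_3$. Outside a set of levels of measure $CT_0$, the set $E^0_\lambda$ is $0$-minimal and $(\epsilon,\nu)$-flat. Apply the last assertion of Lemma \ref{flat}. If $b\ge8$, then $E^0_\lambda\cap B_3$ is null. If $b<8$, then $E^0_\lambda$ contains almost every point of the union of the segments $I^*$. For almost every $z$ in this union we conclude that
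\begin{align*}
\sup_\Omega Mf&\le F_0(z)+CT_0+C\|f-F_0\|_{L^1(B_3)}\\
&\le f(z)+|f-F_0|(z)+C\E_{k,y}.
\end{align*}
Averaging over $z\in I^*$ and integrating in $L$ bounds the total contribution by $C\E_{k,y}$.

\smallskip

In the original coordinates, (1) and (3) contribute at most $C2^{k(Q-1)}\E_{k,y}$ for each pair. This proves \eqref{goal}.

\subsubsection{General functions}
Let $f\in BV(\G)$. By left convolution and cutoffs there are $0\le f_i\in C_c^\infty(\G)$ converging to $|f|$ in $L^{Q/(Q-1)}$, with $\limsup\|\nabla f_i\|_{L^1}\le|Df|(\G)$. Since $M$ is sublinear and bounded on this space, $Mf_i\to Mf$ in $L^{Q/(Q-1)}$. Part (i) follows from the lower semicontinuity of the variation.

\section{Proof of Theorem \ref{thm1} - Sobolev regularity}

Let $f\in W^{1,1}(\G)$, which we may take to be nonnegative. By part (i) it suffices to show that $|DMf|$ is absolutely continuous.

\subsection{Set up}
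We use two results about the Hausdorff measure $\mathcal H^{Q-1}$ of $d$. First, $f$ has a representative for which $\mathcal H^{Q-1}$-almost every point is a Lebesgue point \cite{KKST}. Second, the perimeter measure of a set is carried by its measure-theoretic boundary and vanishes on $\mathcal H^{Q-1}$-null sets \cite{Am}. By the coarea formula, if $0\le w\in BV_{loc}$, then $|Dw|$ vanishes on $\mathcal H^{Q-1}$-null sets and on the set $Z(w)$ of points where $w$ has approximate limit zero.

\smallskip

Put $M_sf=\sup_{r\ge s}A_rf$. This function is bounded, and the inclusion $B(x,r)\subset B(y,r+d(x,y))$ gives
$$M_sf(x)\le\big(1+d(x,y)/s\big)^QM_sf(y).$$
Hence $M_sf$ is Lipschitz. The functions
$$w_0=Mf-f,\qquad w_i=Mf-M_{1/i}f\quad(i\ge1)$$
are nonnegative and belong to $BV_{loc}$. Each of them differs from $Mf$ by a function with absolutely continuous gradient. So it is enough to prove that every Lebesgue point $x$ of $f$ lies in some $Z(w_i)$.

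\subsection{Conclusion}
There is $\varepsilon(s)$, tending to $0$ with $s$, such that
\begin{equation}\label{aplim}
\operatorname*{ap\,lim\,sup}_{y\to x}\ \sup_{r\le s}A_rf(y)\le f(x)+\varepsilon(s).
\end{equation}
Indeed, let $y\in B(x,\rho)$. For $\rho\le r\le s$, the average $A_rf(y)$ exceeds $f(x)$ by at most $2^Q$ times the average of $|f-f(x)|$ over $B(x,2r)$. The radii $r<\rho$ are handled by the weak type $(1,1)$ inequality applied to $|f-f(x)|\one_{B(x,2\rho)}$, as $\rho\to0$.

\smallskip

If $Mf(x)>f(x)$, then $M_{1/i}f(x)>f(x)+\varepsilon(1/i)$ for some $i$. By \eqref{aplim} and the continuity of $M_{1/i}f$, we have $Mf=M_{1/i}f$ on a set of density one at $x$, and so $x\in Z(w_i)$. If $Mf(x)=f(x)$, the same two facts show that the approximate upper limit of $Mf$ at $x$ is at most $f(x)$, and so $x\in Z(w_0)$. This completes the proof of Theorem \ref{thm1}.

\end{document}
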